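\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[all]{xy}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\bb}{\mathfrak{b}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{pro}{Proposition}[section]
\newtheorem{Lem}[pro]{Lemma}
\newtheorem{Cor}[pro]{Corollary}
\newtheorem{Theo}[pro]{Theorem}
\newtheorem*{Theostar}{Theorem}
\newtheorem*{Corstar}{Corollary}
\theoremstyle{definition}
\newtheorem{Exem}[pro]{Example}
\newtheorem{Rem}[pro]{Remark}

\title{Fibers of rational maps and Jacobian cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
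Let $\phi:\PP^m_k\dashrightarrow\PP^n_k$ be given by forms of degree $d$, in characteristic zero. We show that, for every $\ell$, the $\ell$-dimensional fibers of $\phi$ have total degree $O(d^{m-\ell})$. This order is optimal. The bound comes from an inequality, valid for any morphism of projective varieties, between the degrees of the loci where the fiber dimension jumps and the volume of an adjoint divisor. As an application, the maximal number of $\ell$-dimensional linear spaces on a smooth hypersurface of degree $d\geq 3$ in $\PP_k^{2\ell+1}$ has order $d^{\ell+1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, and let $f_0,\ldots,f_n\in k[X_0,\ldots,X_m]$ be forms of degree $d\geq 1$ without common factor. They define a rational map $\phi:\PP^m\dashrightarrow\PP^n$, whose closed image we denote by $\mathscr S$. The closure $\Gamma\subset\PP^m\times\PP^n$ of the graph of $\phi$ is defined by the Rees algebra of $(f_0,\ldots,f_n)$, and it has two projections
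$$
\xymatrix{&\Gamma\ar[dl]_{p}\ar[dr]^{\pi}&\\ \PP^m\ar@{-->}[rr]^{\phi}&&\PP^n.}
$$
The fibers of $\phi$ are by definition those of $\pi$, viewed as subschemes of $\PP^m$. Sorting them by dimension gives the sets
$$
\Y_\ell=\{y\in\PP^n\mid \dim\pi^{-1}(y)=\ell\}.
$$

For $\ell>m-\dim\mathscr S$, the set $\Y_\ell$ records where the parameterization collapses. Such fibers are of interest in geometric modeling \cite{BBC}, and a basic question is how many of them a map of degree $d$ can have. For parameterized surfaces, Tran \cite{Tran} obtained a quadratic bound. Chardin, Cutkosky and Tran then found the correct order for fibers of codimension one.

\begin{Theostar}\cite{CCT}
Suppose that $m\geq2$ and $\dim\mathscr S=m$. For $y\in\Y_{m-1}$, let $h_y$ be an equation of the divisorial part of $\pi^{-1}(y)$. Then
$$\sum_{y\in\Y_{m-1}}\deg(h_y)\leq 3(d-1).$$
\end{Theostar}

Their proof shows that $h_y$ divides the $3$-minors of the Jacobian matrix. A fiber of higher codimension also lies in a degeneracy locus of this matrix, as they observe, provided it is not contained in the base locus. But it is usually not a component of the degeneracy locus, so B\'ezout's theorem does not count it.

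In this paper we treat fibers of all dimensions, including those inside the base locus. Let $Y$ be an irreducible component of $\overline{\Y_\ell}$. Let $W$ run over the components of $\pi^{-1}(Y)$ that dominate $Y$ and have dimension $\dim Y+\ell$, and let $e_W$ be the Samuel multiplicity of the ideal generated by the ideal of $Y$ in $\OO_{\Gamma,W}$. The \emph{fiber degree} of $Y$ is
$$
\fd(Y)=\sum_W e_W\deg\bigl(W\cap\pi^{-1}(y)\bigr),\qquad y\in Y\text{ general}.
$$
For $y\in\Y_{m-1}$ as in the theorem above, $\fd(y)=\deg(h_y)$. We set
$$C_m=3\cdot 2^{\binom m2}(2m+4)^m.$$

\begin{Theostar}[Theorem~\ref{rational}]
For every $\ell>m-\dim\mathscr S$,
$$\sum_{Y}\deg(Y)\fd(Y)\leq C_m\,d^{\,m-\ell},$$
where $Y$ runs over the irreducible components of $\overline{\Y_\ell}$.
\end{Theostar}

The exponent is optimal for all $m$ and $\ell$ (Example~\ref{sharp}). The statement fails in positive characteristic, where $\Y_1$ can have $(d-1)^{2(m-1)}$ points (Example~\ref{charp}). We deduce it from a result on arbitrary projective morphisms, with no hypothesis on singularities.

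\begin{Theostar}[see Theorem~\ref{main}]
Let $X$ be a projective variety of dimension $m$, with a resolution $\widetilde X$, and let $\pi:X\to\PP^n$ be a morphism. Let $A$ be an ample line bundle such that $A$ and $A\otimes\pi^*\OO(-1)$ are globally generated. Then
$$\sum_W A^{\dim W}\cdot W\leq 2^{\binom m2+1}\vol\bigl(K_{\widetilde X}+(m+1)A\bigr),$$
where $W\neq X$ runs over the irreducible components of all the sets
$\{x\in X\mid\dim_x\pi^{-1}(\pi(x))\geq\ell\}$.
\end{Theostar}

The same method makes Chevalley's semicontinuity theorem effective, with the optimal order in the degrees.

\begin{Theostar}[Theorem~\ref{chevalley}]
Let $V\subset\PP^m\times\PP^n$ be the zero set of forms of bidegree at most $(d,d')$, where $d,d'\geq1$. Then the components of codimension $j$ of $\{y\in\PP^n\mid\dim V_y\geq\ell\}$ have total degree at most $C_{m+n}\,d^{\,m-\ell}(d')^{j}$.
\end{Theostar}

For comparison, this set is cut out by resultants of degree $(m-\ell+1)d^{m-\ell}d'$, which only gives the order $(d^{m-\ell}d')^j$. The gain is visible in the following classical problem.

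\begin{Corstar}[Corollary~\ref{planes}]
For $d\geq3$, let $N_\ell(d)$ be the largest number of $\ell$-dimensional linear spaces on a smooth hypersurface of degree $d$ in $\PP^{2\ell+1}$. There is a constant $c_\ell$ such that
$$(2\ell+1)!!\;d^{\,\ell+1}\leq N_\ell(d)\leq c_\ell\,d^{\,\ell+1}.$$
\end{Corstar}

For lines on surfaces, the order $d^2$ goes back to the flecnode divisor of Salmon and Clebsch. Better constants are given in \cite{Segre,BR}, and curves of bounded degree on surfaces are treated in \cite{GZ}. The number $N_2(3)$ is determined in \cite{DIO}. For $\ell\geq2$ we know of no earlier bound of the correct order in $d$. B\'ezout's theorem on the Grassmannian gives the order $d^{(\ell+1)^2}$, and this is attained in positive characteristic.

The proof iterates the Jacobian construction. To each subvariety $Z$ we attach a cycle $J(Z)$ of codimension one, which contains the special fibers of $Z$ with at least their multiplicities (Section~2). The degree of $J(Z)$ depends on the canonical class of $Z$, so degrees alone do not support an induction. The volume of an adjoint divisor does (Section~3).

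Passing repeatedly to critical loci is the idea behind the Thom--Boardman strata \cite{Boardman}. Proposition~\ref{jac} is a quantitative form of the purity of the branch locus, and it rests on a formula of Rees \cite{Rees}. The lifting of pluricanonical forms in Lemma~\ref{ext} is due to Siu \cite{Siu}, with algebraic versions by Kawamata and Nakayama (see \cite[\S11.5]{Laz}). Its use to control volumes of subvarieties comes from Hacon--McKernan \cite{HM} and Takayama \cite{Tak}.

\section{Jacobian cycles and multiplicities}

Varieties are reduced and irreducible, and line bundles are written additively. In Sections~2 and~3 we fix a projective variety $X$, a morphism $\pi:X\to\PP^n$, and an ample line bundle $A$ on $X$. We put $L=\pi^*\OO(1)$ and assume that $A$ and $A-L$ are globally generated. Pull-backs of $A$ are again denoted by $A$.

For a subvariety $Z\subset X$, set $\delta(Z)=\dim Z-\dim\pi(Z)$. Let $V\subset X$ be a closed subset. We call a subvariety $W\subset V$ \emph{extremal in $V$} if $\delta(Z)<\delta(W)$ for every subvariety $Z$ with $W\subsetneq Z\subset V$. By Chevalley's theorem, the sets
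$$E_\ell(V)=\{x\in V\mid \dim_x\bigl(V\cap\pi^{-1}(\pi(x))\bigr)\geq\ell\}$$
are closed.

\begin{Lem}\label{extremal}
The extremal subvarieties of $V$ are the irreducible components of the sets $E_\ell(V)$, $\ell\geq0$. In particular, they are finite in number. A component $W$ of $E_\ell(V)$ satisfies $\delta(W)\geq\ell$.
\end{Lem}

\begin{proof}
Let $W$ be a component of $E_\ell(V)$ and $x$ a general point of $W$. Some component of dimension at least $\ell$ of a fiber of $\pi|_V$ passes through $x$. It lies in $E_\ell(V)$, hence in $W$. Thus $\delta(W)\geq\ell$.

Every subvariety $Z\subset V$ with $\delta(Z)\geq\ell$ lies in $E_\ell(V)$, so $W$ is extremal. Conversely, an extremal $W$ lies in a component $W'$ of $E_{\delta(W)}(V)$. Since $\delta(W')\geq\delta(W)$, we get $W=W'$.
\end{proof}

Let $W$ be extremal in $V$, and let $Z$ be a subvariety with $W\subset Z\subset V$. Then $W$ is extremal in $Z$, and it is a component of $Z\cap\pi^{-1}(\pi(W))$. Hence the ideal of $\pi(W)$ generates in $\OO_{Z,W}$ an ideal that is primary to the maximal ideal. We denote its Samuel multiplicity by $e_W(Z)$. Thus $e_W(Z)\geq1$ and $e_W(W)=1$. We put $e_W(Z)=0$ if $W\not\subset Z$, and extend $e_W$ linearly to cycles.

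Let $Z\subset X$ be a subvariety of dimension $r$, and let $\mu:\widetilde Z\to Z$ be a resolution. A nonzero section $\sigma\in H^0(\widetilde Z,K_{\widetilde Z}+aA)$ defines an effective cycle of dimension $r-1$,
$$[\sigma]=\mu_*\dv(\sigma).$$
Neither the space of sections nor this cycle depends on the resolution.

Since $A$ defines a finite morphism, there are $\sigma_0,\ldots,\sigma_r\in H^0(X,A)$ such that the functions $u_i=\sigma_i/\sigma_0$, $1\leq i\leq r$, form a transcendence basis of $k(Z)$. For any such choice,
\begin{equation}\label{jacobian}
\sigma_0^{r+1}\,du_1\wedge\cdots\wedge du_r=\sum_{i=0}^r(-1)^i\sigma_i\,d\sigma_0\wedge\cdots\wedge\widehat{d\sigma_i}\wedge\cdots\wedge d\sigma_r
\end{equation}
is a nonzero regular section of $K_{\widetilde Z}+(r+1)A$.

We will use the following theorem of Rees \cite{Rees}. Let $\OO$ be the local ring of a variety along a proper subvariety, and let $\qq$ be primary to the maximal ideal. Let $\nu_1,\ldots,\nu_t$ be the Rees valuations of $\qq$, that is, those given by the components of the exceptional divisor of the normalized blow-up of $\qq$. Then there are positive integers $d_j$ such that
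\begin{equation}\label{rees}
e(\qq,\OO/h\OO)=\sum_{j=1}^t d_j\nu_j(h)
\end{equation}
for every nonzero $h$ in the maximal ideal.

\begin{pro}\label{jac}
Let $Z\subset X$ be a subvariety of dimension $r\geq1$, and let $a\geq r+1$. There is a nonzero $\sigma\in H^0(\widetilde Z,K_{\widetilde Z}+aA)$ such that the cycle $J(Z)=[\sigma]$ satisfies
$$e_W(J(Z))\geq e_W(Z)$$
for every $W\neq Z$ that is extremal in $Z$. In particular, the support of $J(Z)$ contains every such $W$.
\end{pro}

We call $J(Z)$ a \emph{Jacobian cycle} of $Z$.

\begin{proof}
Put $s=\dim\pi(Z)$. Choose a linear form $\lambda_0$ on $\PP^n$ and a section $\tau$ of $A-L$ such that $\sigma_0=\tau\lambda_0$ does not vanish identically on any extremal subvariety of $Z$. Choose linear forms $\lambda_1,\ldots,\lambda_s$ such that the $\lambda_i/\lambda_0$ are algebraically independent on $\pi(Z)$, and put $\sigma_i=\tau\lambda_i$. Then choose $\sigma_{s+1},\ldots,\sigma_r\in H^0(X,A)$ so that the $u_i=\sigma_i/\sigma_0$ form a transcendence basis of $k(Z)$. We set
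$$\theta=du_1\wedge\cdots\wedge du_r,\qquad \sigma=\sigma_0^{a}\,\theta.$$
By \eqref{jacobian}, $\sigma$ is a nonzero regular section.

Let $W\neq Z$ be extremal in $Z$. Put $Y=\pi(W)$, $w=\dim W$, $b=\dim Y$ and $c=r-w\geq1$. The inequality $\delta(Z)<\delta(W)$ reads
\begin{equation}\label{gap}
s-b\geq c+1.
\end{equation}
Let $\OO=\OO_{Z,W}$, and let $\qq\subset\OO$ be generated by the ideal of $Y$. Choose generators $g_1,\ldots,g_c$ of a reduction of $\qq$, and elements $z_1,\ldots,z_w\in\OO$ lifting a transcendence basis of $k(W)$. We compare $\theta$ with
$$\theta_0=dg_1\wedge\cdots\wedge dg_c\wedge dz_1\wedge\cdots\wedge dz_w$$
along a Rees valuation $\nu$ of $\qq$.

The normalized blow-up of $\qq$ is finite over $\PP^{c-1}_{\OO}$ by means of $(g_1:\cdots:g_c)$. The divisor corresponding to $\nu$ has dimension $c-1$ over $k(W)$, so it maps onto $\PP^{c-1}_{k(W)}$. Hence $\nu(g_i)=\nu(\qq)$ for all $i$. Moreover, the residues of $g_2/g_1,\ldots,g_c/g_1,z_1,\ldots,z_w$ form a transcendence basis over $k$ of the residue field of $\nu$.

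Let $\Omega$ be the module of logarithmic $1$-forms over the valuation ring of $\nu$. It is free of rank $r$ and contains $dh/h$ for every $h\in k(Z)^*$. The form $dg_1/g_1$ has residue $\nu(g_1)$, which is nonzero in $k$. As the characteristic is zero, it follows that
$$\frac{dg_1}{g_1},\quad d\Bigl(\frac{g_2}{g_1}\Bigr),\ \ldots,\ d\Bigl(\frac{g_c}{g_1}\Bigr),\quad dz_1,\ \ldots,\ dz_w$$
is a basis of $\Omega$. Therefore $\theta_0$ is $g_1^c$ times a generator of $\bigwedge^r\Omega$. In particular $\theta_0\neq0$.

On the other hand, $du_1\wedge\cdots\wedge du_s$ is the pull-back of an $s$-form on $\PP^n$ that is regular at the generic point of $Y$. At this point $\Omega^1_{\PP^n}$ has a basis $dt_1,\ldots,dt_b,dy_1,\ldots,dy_{n-b}$, where the $y_i$ generate the ideal of $Y$. Every exterior monomial of degree $s$ in this basis contains at least $s-b$ factors $dy_i$, and each $dy_i$ pulls back to an element of $\qq\Omega$. Since $u_{s+1},\ldots,u_r\in\OO$, we obtain $\theta\in\qq^{s-b}\bigwedge^r\Omega$. By \eqref{gap}, the rational function $f=\theta/\theta_0$ satisfies
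\begin{equation}\label{val}
\nu(f)\geq(s-b-c)\,\nu(\qq)\geq\nu(g_1)
\end{equation}
for every Rees valuation $\nu$ of $\qq$.

Over $\Spec\OO$, the section $\sigma_0$ is invertible and the form $\theta_0$ is regular on $\widetilde Z$. Hence $J(Z)\geq\dv(f)$ as cycles on $\Spec\OO$. By the associativity formula for multiplicities, the left side of \eqref{rees} equals $e_W(\dv(h))$. Thus $e_W(\dv(h))=\sum_jd_j\nu_j(h)$ for all $h\in k(Z)^*$, by additivity. Now \eqref{val} gives
$$e_W(J(Z))\geq e_W(\dv(f))\geq e_W(\dv(g_1))=e(\qq,\OO/g_1\OO)=e(\qq,\OO).$$
The last equality holds because $g_1$ is a nonzerodivisor and $g_1,\ldots,g_c$ is a system of parameters generating a reduction of $\qq$.
\end{proof}

\section{Adjoint volumes and extension of sections}

The volume of a divisor $D$ on a smooth projective variety of dimension $r$ is $\vol(D)=\limsup_q r!\,h^0(qD)/q^r$. It is homogeneous of degree $r$, continuous in the class of $D$, and equal to $D^r$ if $D$ is nef \cite[\S2.2.C]{Laz}.

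If $|D|\neq\emptyset$, let $M$ be the free part of $|D|$ on a resolution of its base ideal, and put $D^{[r]}=M^r$. Then $D^{[r]}\leq\vol(D)$. If $D$ is big, Fujita's approximation theorem \cite[Theorem~11.4.11]{Laz} gives
\begin{equation}\label{fujita}
\vol(D)=\lim_{q=j!,\ j\to\infty}\frac{(qD)^{[r]}}{q^r}.
\end{equation}

Fix an integer $a$. The \emph{adjoint volume} of a subvariety $Z\subset X$ is
$$v(Z)=\vol(K_{\widetilde Z}+aA).$$
It does not depend on the resolution. A point has adjoint volume $1$. We extend $v$ linearly to cycles.

\begin{Lem}\label{basic}
Let $Z\subset X$ be a subvariety of dimension $r$, and let $\mu:\widetilde Z\to Z$ be a resolution.
\begin{enumerate}
\item[\em(i)] If $a\geq r+2$, then $v(Z)\geq A^r\cdot Z$.
\item[\em(ii)] If $S$ is a smooth projective variety and $S\to Z$ is surjective and generically finite of degree $t$, then $\vol(K_S+aA)\geq t\,v(Z)$.
\item[\em(iii)] If $a\geq r+1$, then a prime divisor of $\widetilde Z$ that is not contracted by $\mu$ is not a fixed component of $|K_{\widetilde Z}+aA|$.
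\end{enumerate}
\end{Lem}

\begin{proof}
(i) The divisor $K_{\widetilde Z}+(a-1)A$ is effective by \eqref{jacobian}.

(ii) After blowing up $S$, we may assume that it maps to $\widetilde Z$. Then $K_S$ is the pull-back of $K_{\widetilde Z}$ plus an effective divisor. Pulling back multiplies the self-intersection of a free divisor by $t$, so \eqref{fujita} gives the claim.

(iii) By the vanishing theorems of Grauert--Riemenschneider and Kawamata--Viehweg, $H^i(Z,\mu_*\omega_{\widetilde Z}\otimes A^j)=0$ for $i,j\geq1$. Hence $\mu_*\omega_{\widetilde Z}\otimes A^a$ is $0$-regular with respect to $A$, and so it is globally generated \cite[Theorem~1.8.5]{Laz}. Since $\mu$ is finite over the points of codimension one of $Z$, the map $\mu^*\mu_*\omega_{\widetilde Z}\to\omega_{\widetilde Z}$ is surjective above these points.
\end{proof}

The next lemma is the first step in Siu's proof of the invariance of plurigenera. We include the argument in the form that we need.

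\begin{Lem}\label{ext}
Let $P$ be a smooth projective variety of dimension $r\geq2$. Let $S\subset P$ be a smooth prime divisor and $B$ a nef and big divisor on $P$. Put $N=K_P+S+B$, and assume that $N|_S$ is big. Let $G=rG_0$ with $G_0$ very ample. Then, for every $q\geq1$, the image of
$$H^0(P,qN+G)\longrightarrow H^0(S,(qN+G)|_S)$$
contains $H^0(S,qN|_S)\cdot H^0(S,G|_S)$.
\end{Lem}

\begin{proof}
Let $\JJ_q=\JJ(\|qN|_S\|)\subset\OO_S$ be the asymptotic multiplier ideal, with $\JJ_0=\OO_S$. We use three standard properties \cite[Theorem~11.1.8 and Corollary~11.2.13]{Laz}. First, $0\neq\JJ_q\subset\JJ_{q-1}$. Second, every section of $qN|_S$ vanishes along $\JJ_q$. Third, the sheaf
$$\mathcal F_q=\JJ_{q-1}\otimes\OO_S(qN+G)$$
is globally generated. This holds because $(qN+G)|_S$ is the sum of $K_S$, of $(q-1)N|_S$, of $(r-1)G_0|_S$ and of the ample divisor $(G_0+B)|_S$.

By the first two properties, it suffices to extend every section of $\mathcal F_q$ to $P$. Let $\bb_q$ be the base ideal of $|qN+G|$. We prove the extension statement by induction on $q$, together with the inclusion $\JJ_q\subset\bb_q\OO_S$. This inclusion is clear for $q=0$.

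Assume that $\JJ_{q-1}\subset\bb_{q-1}\OO_S$. Then $\bb_{q-1}$ does not vanish along $S$. Take a resolution $\rho:P'\to P$ of $\bb_{q-1}$ that is an isomorphism over the generic point of $S$, and for which the strict transform $S'$ is smooth. Write $\bb_{q-1}\OO_{P'}=\OO(-F)$. The divisor $M=\rho^*((q-1)N+G)-F$ is free, so $H^1(P',K_{P'}+M+\rho^*B)=0$ by Kawamata--Viehweg vanishing. Hence
$$H^0(P',K_{P'}+S'+M+\rho^*B)\longrightarrow H^0\bigl(S',K_{S'}+(M+\rho^*B)|_{S'}\bigr)$$
is surjective.

A section $\eta$ of $\mathcal F_q$ vanishes along $\bb_{q-1}\OO_S$, so its pull-back to $S'$ lies in the target of this map. Lift it to $P'$ and push it forward to $P$. The result is a section of $qN+G$ that agrees with $\eta$ at the generic point of $S$, hence on all of $S$. Since such sections generate $\mathcal F_q$, we also get $\JJ_q\subset\JJ_{q-1}\subset\bb_q\OO_S$.
\end{proof}

\begin{pro}\label{volume}
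Let $Z\subset X$ be a subvariety of dimension $r\geq1$, and let $a\geq r+1$. Every nonzero $\sigma\in H^0(\widetilde Z,K_{\widetilde Z}+aA)$ satisfies
$$v([\sigma])\leq 2^{r-1}v(Z).$$
\end{pro}

\begin{proof}
Put $D=K_{\widetilde Z}+aA$ and $R=\dv(\sigma)$. If $r=1$, both sides equal $\deg D$. Assume that $r\geq2$.

Let $S_1,\ldots,S_t$ be the components of $R$ that are not contracted by $\mu$, and let $e_i$ be the multiplicity of $S_i$ in $R$. We choose the resolution so that each $S_i$ is smooth. The divisor
$$D_i=(D+S_i)|_{S_i}=K_{S_i}+aA|_{S_i}$$
is big by Lemma~\ref{basic}\,(i) and (ii). By Lemma~\ref{basic}\,(ii), it is enough to prove that
\begin{equation}\label{goal}
\sum_{i=1}^t e_i\vol(D_i)\leq 2^{r-1}\vol(D).
\end{equation}

By Lemma~\ref{basic}\,(iii), some $R'\in|D|$ contains none of the $S_i$. Let $q$ be a large multiple of all the $e_i$. The divisor
$$T_i=\frac q{e_i}(R-e_iS_i)+\Bigl(q-\frac q{e_i}\Bigr)R'$$
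is effective, does not contain $S_i$, and is linearly equivalent to $q(D-S_i)$. Fix $G$ as in Lemma~\ref{ext}, independently of $q$ and $i$. Then
$$2qD+G\sim q(D+S_i)+G+T_i.$$
By Lemma~\ref{ext} with $B=aA$, the trace of $|2qD+G|$ on $S_i$ contains the complete system $|qD_i|$ plus a fixed effective divisor.

Pass to a smooth model of $\widetilde Z$ that resolves the base ideals of $|D|$ and $|2qD+G|$. Let $M_1$ and $M$ be the respective free parts, and let $S_i'$ be the strict transform of $S_i$. On a suitable model of $S_i'$, the restriction of $M$ is the free part of $|qD_i|$ plus an effective divisor. Both the restriction and the free part are nef, so
$$(qD_i)^{[r-1]}\leq M^{r-1}\cdot S_i'.$$

No $S_i$ is fixed in $|D|$. Hence the member of $|M_1|$ defined by $\sigma$ contains $\sum e_iS_i'$. Also, $M-2qM_1$ is linearly equivalent to an effective divisor, because the base ideal of $|2qD+G|$ contains the $2q$-th power of the base ideal of $|D|$. As $M$ is nef, we obtain
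$$\sum_{i=1}^te_i\,(qD_i)^{[r-1]}\leq M^{r-1}\cdot M_1\leq\frac{M^r}{2q}\leq\frac{\vol(2qD+G)}{2q}.$$
Divide by $q^{r-1}$ and let $q=j!$ tend to infinity. Then \eqref{goal} follows from \eqref{fujita} and the continuity of the volume.
\end{proof}

\section{Bound for the $\ell$-dimensional fibers of a rational map $\phi:\PP^m\dashrightarrow\PP^n$}

We first prove the general inequality. By Lemma~\ref{extremal}, it contains the one stated in the introduction.

\begin{Theo}\label{main}
Let $X$, $\pi$ and $A$ be as in Section~2, with $\dim X=m$. Then
$$\sum_W e_W(X)\,A^{\dim W}\cdot W\leq 2^{\binom m2+1}\vol\bigl(K_{\widetilde X}+(m+1)A\bigr),$$
where $W\neq X$ runs over the extremal subvarieties of $X$.
\end{Theo}

\begin{proof}
Take $a=m+1$. Choose a Jacobian cycle $J(Z)$ for each subvariety $Z\subset X$ of positive dimension, and extend $J$ linearly. Define effective cycles $\ZZ_r$ of dimension $r$ by
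$$\ZZ_m=[X],\qquad \ZZ_{r-1}=J(\ZZ_r).$$
By Proposition~\ref{volume},
\begin{equation}\label{tower}
v(\ZZ_w)\leq 2^{\binom m2-\binom w2}\,v(X)\qquad(0\leq w\leq m).
\end{equation}

Let $W\neq X$ be extremal of dimension $w$. Since $\delta(W)>\delta(X)\geq0$, we have $1\leq w\leq m-1$. As $W$ is extremal in every subvariety that contains it, Proposition~\ref{jac} gives
$$e_W(X)=e_W(\ZZ_m)\leq e_W(\ZZ_{m-1})\leq\cdots\leq e_W(\ZZ_w).$$
The last number is the coefficient of $W$ in $\ZZ_w$. Lemma~\ref{basic}\,(i) therefore yields
$$\sum_{\dim W=w}e_W(X)\,A^w\cdot W\leq\sum_{\dim W=w}e_W(X)\,v(W)\leq v(\ZZ_w).$$
We conclude by \eqref{tower}, since $\sum_{w\geq1}2^{-\binom w2}<2$.
\end{proof}

We return to the notation of the introduction. Let $H$ and $L$ be the pull-backs of the hyperplane classes of $\PP^m$ and $\PP^n$ to $\PP^m\times\PP^n$. Consider a subvariety $W\subset\PP^m\times\PP^n$ whose image $Y\subset\PP^n$ has general fiber $W_y$ of dimension $\ell$. Since $H$ and $L$ are nef, for positive integers $d,d'$ we have
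\begin{equation}\label{mixed}
\begin{aligned}
(dH+d'L)^{\dim W}\cdot W&\geq d^{\,\ell}(d')^{\dim Y}\,H^\ell L^{\dim Y}\cdot W\\
&=d^{\,\ell}(d')^{\dim Y}\deg(Y)\deg(W_y).
\end{aligned}
\end{equation}

\begin{Theo}\label{rational}
Let $\phi:\PP^m\dashrightarrow\PP^n$ be defined by forms of degree $d$. The extremal subvarieties $W\neq\Gamma$ of $\Gamma$ satisfy
\begin{equation}\label{total}
\sum_We_W(\Gamma)\,(dH+L)^{\dim W}\cdot W\leq C_m\,d^{\,m}.
\end{equation}
In particular, for every $\ell>m-\dim\mathscr S$,
$$\sum_Y\deg(Y)\fd(Y)\leq C_m\,d^{\,m-\ell},$$
where $Y$ runs over the irreducible components of $\overline{\Y_\ell}$.
\end{Theo}

\begin{proof}
We apply Theorem~\ref{main} to $X=\Gamma$ and $A=dH+L$. On $\widetilde\Gamma$, the divisor $dH-L$ is effective, because it is defined by the ideal $(f_0,\ldots,f_n)$. As $\widetilde\Gamma\to\PP^m$ is birational, we get
$$\vol\bigl(K_{\widetilde\Gamma}+(m+1)A\bigr)\leq\vol\bigl(K_{\PP^m}+2(m+1)dH\bigr)\leq(2m+2)^m d^{\,m}.$$
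This proves \eqref{total}.

The set $\Y_\ell$ is open in the closed set $\pi(E_\ell(\Gamma))$. Hence every component $Y$ of $\overline{\Y_\ell}$ is a component of $\pi(E_\ell(\Gamma))$, and the general fiber over $Y$ has dimension $\ell$. Let $W$ be one of the varieties in the definition of $\fd(Y)$. It lies in a component $W'$ of $E_\ell(\Gamma)$. Then $\pi(W')=Y$, so $\dim W'\leq\dim Y+\ell$ and $W=W'$. Thus $W$ is extremal, and $W\neq\Gamma$ because $\delta(W)=\ell>\delta(\Gamma)$. The second inequality now follows from \eqref{total} and \eqref{mixed}.
\end{proof}

\begin{Rem}$\;$
\begin{enumerate}
\item[(i)] Exchanging the two factors in \eqref{mixed} gives a bound in the source. The varieties $p(W)\subset\PP^m$ of codimension $c$, for $W$ extremal, have total degree at most $C_md^{\,c}$.
\item[(ii)] We do not determine the best constant. For $\ell=m-1$, the constant of \cite{CCT} is much smaller than $C_m$.
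\end{enumerate}
\end{Rem}

The exponent is optimal for each $\ell$ and for each possible dimension of $Y$.

\begin{Exem}\label{sharp}
Write $m=c+\ell+b$ with $c,\ell\geq1$ and $b\geq0$. Take affine coordinates $x_1,\ldots,x_c$, $y_1,\ldots,y_\ell$, $z_1,\ldots,z_b$ on the chart $X_0\neq0$. Let $d\geq2$, and let $g$ be a polynomial of degree $d-1$ in one variable with distinct roots. Define $\phi$ by homogenizing in degree $d$ the polynomials
$$1,\qquad x_i,\qquad g(x_i)\,y_j,\qquad z^\beta\quad(1\leq|\beta|\leq d).$$
This map is birational onto its image. For each of the $(d-1)^c$ tuples $\alpha$ of roots of $g$, it maps $\{x=\alpha\}$ to a Veronese variety $Y_\alpha$ of dimension $b$ and degree $d^{\,b}$, with fibers of dimension $\ell$. It is injective on the rest of the chart.

Above the chart of $\PP^n$ where the first coordinate is nonzero, the points of $\Gamma$ with $X_0=0$ project into a linear space of dimension $\ell-1$ in $\PP^m$. Hence the $Y_\alpha$ are components of $\overline{\Y_\ell}$, and
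$$\sum_\alpha\deg(Y_\alpha)\fd(Y_\alpha)\geq(d-1)^c\,d^{\,b}\geq(d-1)^{m-\ell}.$$
\end{Exem}

\begin{Exem}\label{charp}
Consider an algebraically closed field of positive characteristic, and let $q$ be a power of the characteristic. For $m\geq2$, let $\phi$ be given by the forms
$$X_i^qX_j-X_iX_j^q\qquad(0\leq i<j\leq m)$$
of degree $d=q+1$. It sends a point to the line joining it to its Frobenius image $F(x)$. The fiber over a line $\Lambda$ lies in $\Lambda\cap F^{-1}(\Lambda)$. So $\Y_1$ is the set of lines defined over $\mathbb F_q$, which has at least $(d-1)^{2(m-1)}$ elements.

Assuming separability does not restore \eqref{total}. Add a variable $X_{m+1}$, together with all monomials of degree $d$ divisible by it. The resulting map on $\PP^{m+1}$ is birational onto its image, and the same lines are extremal. For $m\geq3$ their number is not $O(d^{\,m})$.
\end{Exem}

\section{Bound for the number of linear spaces on a hypersurface}

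We now apply the same construction to an arbitrary system of equations with parameters. For $V\subset\PP^m\times\PP^n$ and $y\in\PP^n$, we denote by $V_y\subset\PP^m$ the fiber of $V$ over $y$.

\begin{Theo}\label{chevalley}
Let $V\subset\PP^m\times\PP^n$ be the zero set of forms of bidegree at most $(d,d')$, where $d,d'\geq1$. Then, for all $\ell,j\geq0$, the irreducible components of codimension $j$ in $\PP^n$ of the set $\{y\mid\dim V_y\geq\ell\}$ have total degree at most
$$C_{m+n}\,d^{\,m-\ell}(d')^{j}.$$
\end{Theo}

\begin{proof}
Let $X=\PP^m\times\PP^n$ and $N=m+n$, and let $\pi$ be the second projection. Put $A=dH+d'L$ and $a=N+2$. After multiplying the equations by monomials, we may assume that $V$ is the zero set of sections of $A$.

To each subvariety $Z\subset X$ of dimension $r\geq1$ we attach a cycle $J'(Z)$. If $Z\subset V$, we take a Jacobian cycle of $Z$. Otherwise, we choose an equation $g$ of $V$ that does not vanish identically on $Z$, and a nonzero section $\sigma$ of $K_{\widetilde Z}+(a-1)A$, which exists by \eqref{jacobian}. We then put $J'(Z)=[g\sigma]$. In both cases, the support of $J'(Z)$ contains every $W\subsetneq Z$ that is extremal in $V$. Moreover $v(J'(Z))\leq2^{r-1}v(Z)$ by Proposition~\ref{volume}.

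Define $\ZZ_N=[X]$ and $\ZZ_{r-1}=J'(\ZZ_r)$. Every extremal subvariety of $V$ of dimension $w$ is then a component of $\ZZ_w$, and $v(\ZZ_w)\leq2^{\binom N2-\binom w2}v(X)$. We have
$$v(X)=\binom Nm(ad-m-1)^m(ad'-n-1)^n\leq(2N+4)^Nd^{\,m}(d')^n.$$
Since $\sum_{w\geq0}2^{-\binom w2}<3$, Lemma~\ref{basic}\,(i) gives
$$\sum_{W\text{ extremal in }V}A^{\dim W}\cdot W\leq C_N\,d^{\,m}(d')^n.$$

Each component $Y$ of $\{y\mid\dim V_y\geq\ell\}=\pi(E_\ell(V))$ is the image of a component $W$ of $E_\ell(V)$. By Lemma~\ref{extremal}, $W$ is extremal and $\delta(W)\geq\ell$. If $Y$ has codimension $j$, then $A^{\dim W}\cdot W\geq d^{\,\ell}(d')^{n-j}\deg(Y)$ by \eqref{mixed}. Summing over these $Y$ completes the proof.
\end{proof}

Both exponents are optimal. Indeed, forms of bidegree at most $(d,d')$ cut out a union of $d^{m-\ell}(d')^j$ disjoint affine pieces $\{x=\alpha,\ y=\beta\}$ in suitable charts. A linear change of the parameters would merge their images, so we separate them as follows. Choose a polynomial $g$ of degree $d$ and a polynomial $h$ of degree $d'$ in one variable, both with distinct roots, and set $x'=(x_1,\ldots,x_{m-\ell})$. For $j\geq1$ and general constants $\lambda_i$, impose
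$$g(x_i)=0\quad(1\leq i\leq m-\ell),\qquad h(y_1)=\sum_i\lambda_ix_i,\qquad h(y_2)=\cdots=h(y_j)=0.$$
The $d^{m-\ell}$ possible values of $x'$ give $d^{m-\ell}(d')^j$ distinct linear spaces of codimension $j$ in the parameter space, with fibers of dimension $\ell$. At infinity in $\PP^m$, the homogenized equations force $x'=0$, so the fibers there have dimension less than $\ell$. These linear spaces are therefore components of the jump locus.

In the next statement, the degree of a closed set is the sum of the degrees of its irreducible components.

\begin{Cor}\label{families}
Let $B\subset\PP^n$ be locally closed, and let $U\subset\PP^m\times B$ be a closed subset whose fibers $U_b$ are irreducible of dimension $\ell$. There is a constant $C$, depending only on $U$, with the following property. For every $T\subset\PP^m$ defined by forms of degree at most $d$, the closure of
$$F(T)=\{b\in B\mid U_b\subset T\}$$
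has degree at most $C\,d^{\,m-\ell}$. In particular, $F(T)$ has at most $C\,d^{\,m-\ell}$ isolated points.
\end{Cor}

\begin{proof}
The closure $\overline U\subset\PP^m\times\PP^n$ is defined by forms of bidegree at most $(d_0,d_0)$, for some $d_0\geq1$. So $V=\overline U\cap(T\times\PP^n)$ is defined by forms of bidegree at most $(dd_0,d_0)$. The set $\{y\mid\dim V_y\geq\ell\}$ lies in $\overline B$. Its intersection with the open subset $B$ of $\overline B$ is $F(T)$, because each $U_b$ is irreducible. Hence $\overline{F(T)}$ is a union of components of this set, and Theorem~\ref{chevalley} applies.
\end{proof}

This covers the Grassmannian of $\ell$-dimensional linear spaces. More generally, it covers the open set of integral subschemes in any Hilbert scheme of $\PP^m$. For instance, a hypersurface of degree $d$ in $\PP^m$ contains $O(d^{m-1})$ isolated lines, whatever its singularities.

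\begin{Cor}\label{planes}
For each $\ell\geq1$ there is a constant $c_\ell$ such that every smooth hypersurface of degree $d\geq3$ in $\PP^{2\ell+1}$ contains at most $c_\ell\,d^{\,\ell+1}$ linear spaces of dimension $\ell$. The Fermat hypersurface contains at least $(2\ell+1)!!\;d^{\,\ell+1}$ of them.
\end{Cor}

\begin{proof}
By Corollary~\ref{families}, the upper bound follows once we know that every such linear space $\Lambda$ is isolated. This is known (see Starr's appendix to \cite{BHB}), and we recall the argument.

Choose coordinates $x_0,\ldots,x_\ell,y_0,\ldots,y_\ell$ with $\Lambda=\{y=0\}$. Modulo $(y_0,\ldots,y_\ell)^2$, the equation of the hypersurface is $\sum y_ig_i(x)$. By smoothness the $g_i$ have no common zero on $\Lambda$, so they form a regular sequence of forms of degree $d-1\geq2$. A first order deformation of $\Lambda$ in the hypersurface is a linear syzygy of the $g_i$. All their syzygies are generated by the Koszul ones, so the deformation is zero.

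For the Fermat hypersurface, split the $2\ell+2$ coordinates into pairs, which can be done in $(2\ell+1)!!$ ways. On each pair impose $X_i=\zeta X_j$ with $\zeta^d=-1$. Each splitting gives $d^{\ell+1}$ linear spaces, and all of them are distinct.
\end{proof}

\begin{Exem}
In positive characteristic, let $q$ be a power of the characteristic and $d=q+1$. The Fermat hypersurface of degree $d$ in $\PP^{2\ell+1}$ is smooth and Hermitian over $\mathbb F_{q^2}$. Its maximal isotropic subspaces give $\prod_{i=0}^\ell(q^{2i+1}+1)$ linear spaces of dimension $\ell$. This number has order $d^{(\ell+1)^2}$, so Theorem~\ref{chevalley} and its corollaries also require characteristic zero.
\end{Exem}

\begin{thebibliography}{99}

\bibitem{BR} T. Bauer and S. Rams, \emph{Counting lines on projective surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{24} (2023).

\bibitem{Boardman} J. M. Boardman, \emph{Singularities of differentiable maps}, Publ. Math. IH\'ES \textbf{33} (1967), 21--57.

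\bibitem{BBC} N. Botbol, L. Bus\'e and M. Chardin, \emph{Fitting ideals and multiple points of surface parameterizations}, J. Algebra \textbf{420} (2014), 486--508.

\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \emph{The density of rational points on non-singular hypersurfaces, II}, with an appendix by J. M. Starr, Proc. London Math. Soc. \textbf{93} (2006), 273--303.

\bibitem{CCT} M. Chardin, S. D. Cutkosky and Q. H. Tran, \emph{Fibers of rational maps and Jacobian matrices}, J. Algebra \textbf{571} (2021), 40--54.

\bibitem{DIO} A. Degtyarev, I. Itenberg and J. C. Ottem, \emph{Planes in cubic fourfolds}, Algebr. Geom. \textbf{10} (2023).

\bibitem{GZ} L. Guth and J. Zahl, \emph{Algebraic curves, rich points, and doubly-ruled surfaces}, Amer. J. Math. \textbf{140} (2018), 1187--1229.

\bibitem{HM} C. D. Hacon and J. McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. \textbf{166} (2006), 1--25.

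\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{Rees} D. Rees, \emph{Degree functions in local rings}, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 1--7.

\bibitem{Segre} B. Segre, \emph{The maximum number of lines lying on a quartic surface}, Quart. J. Math. \textbf{14} (1943), 86--96.

\bibitem{Siu} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998), 661--673.

\bibitem{Tak} S. Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. \textbf{165} (2006), 551--587.

\bibitem{Tran} Q. H. Tran, \emph{Bound for the number of one-dimensional fibers of a projective morphism}, J. Algebra \textbf{494} (2018), 220--236.

\end{thebibliography}

\end{document}
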